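\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\ys}{y_{\mathrm s}}
\newcommand{\gc}{g_{\mathrm c}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\title{Planar lattice surfaces in high dimension are branched polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study the planar random surface model, in which spheres are glued from
  unit squares of $\Z^d$. In 1984, Durhuus, Fr\"ohlich and J\'onsson showed,
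  under unproved hypotheses, that these surfaces degenerate into branched
  polymers. We prove this unconditionally for every $d\geq 10^4$. We write the
  two-point function as a geometric series over a chain of simple blocks, and
  bound the number of blocks by viewing them as arrangements of closed curves.
  We obtain the asymptotic number of surfaces, the exponents $\gamma=1/2$ and
  $\nu=1/4$, and an area law that persists at the critical point. The distances
  and positions of random points on a large surface converge to those of
  Brownian motion indexed by the Brownian tree.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

One of the earliest attempts to put a string on a lattice is due to Weingarten
\cite{Wei80}, who proposed to sum over surfaces glued from unit squares of
$\Z^d$, with a weight exponential in the area. If the topology is that of the
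sphere, the number of such surfaces grows only exponentially \cite{EK82,DFJ83}.
The resulting \emph{planar random surface model} therefore has a critical point,
and the basic problem is to determine its critical behavior.

The accepted answer was given by Durhuus, Fr\"ohlich and J\'onsson \cite{DFJ84}:
large surfaces are \emph{branched polymers}. The susceptibility diverges with
exponent $\gamma=1/2$, the mass vanishes with exponent $\nu=1/4$, the two-point
function scales to a free propagator, and the string tension does not vanish at
the critical point. Their derivation is conditional. It assumes that the
susceptibility diverges, both in the model and in a coarse-grained version of
it. The picture is supported by simulations \cite{KO83} and by large-dimension
expansions in the spirit of \cite{DPS79}; see the monographs \cite{FFS92,ADJ97}.
To our knowledge, it has not been proved in any dimension, and neither has the
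divergence of the susceptibility. Tree-like limits are known for some other
decorated maps, notably for critical Fortuin--Kasteleyn maps with $q>4$
\cite{Fen23,OAI26}, a model with an exact encoding that has no known counterpart
here.

\bigskip

Our starting point is the study of \emph{block-weighted} quadrangulations, in
which each simple component receives a weight $u$. These have a phase transition
at $u=9/5$, above which they are tree-like \cite{FS24}. Bouttier, Guitter and
Manet \cite{BGM26} recently computed their distance-dependent two-point function.
Distances add up along the chain of blocks between two marked points, so that
this function is a geometric series in the two-point function of one block. In
the tree-like phase, the ratio of the series reaches $1$ while the generating
function of blocks is still analytic, and a saddle-point analysis yields the
distance profile.

A lattice surface is a block-weighted quadrangulation in which the weight of a
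block is its number of embeddings. This decomposition was already the basis of
\cite{DFJ84}. We combine it with the distance bookkeeping and the saddle-point
scheme of \cite{BGM26}, the geometric series now being a series of matrices. What
is missing is any formula for the blocks. The main new ingredient of this paper
is an estimate that replaces such a formula: for $d\geq10^4$, the generating
function of blocks is analytic beyond the point where the ratio reaches $1$. We
deduce all the conclusions listed above (Theorems~\ref{thm:enum}
and~\ref{thm:exponents}), together with a scaling limit
(Theorem~\ref{thm:limit}) of the kind known for high-dimensional lattice trees
\cite{DS98}. The dimensions $2\leq d<10^4$ remain open.

The estimate rests on a reduction of each block to a kernel. The idea of
contracting long ladders goes back to Wright \cite{Wri77}. It is used for tensor
models in \cite{GS16}, and in \cite{BCTV22} for the expansion of multi-matrix
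models in the inverse number of matrices \cite{Fer19}, whose planar diagrams are
closely related to ours. Those works classify diagrams order by order. At fixed
$d$ we must instead sum over all orders.

\subsection{Basic definitions and notations}

A \emph{quadrangulation} is a planar map whose faces all have degree four. It is
\emph{simple} if it has no multiple edges, and \emph{rooted} if an oriented edge
is distinguished. We write $\dist$ for the graph distance. A \emph{plaquette} is
a unit square of $\Z^d$. We assume $d\geq3$ and set
\[
  E:=\{\pm e_1,\ldots,\pm e_d\},\qquad D:=2(d-1).
\]

A \emph{surface} is a pair $\Sigma=(\cQ,\phi)$, where $\cQ$ is a rooted
quadrangulation and $\phi$ maps its vertices to $\Z^d$, in such a way that the
contour of each face is sent to the contour of a plaquette. There is no
self-avoidance constraint. Unless stated otherwise, the root edge is sent to
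$(0,e_1)$. The number of faces is always even (Lemma~\ref{lem:strands}), and we
call half of it the \emph{size} $|\Sigma|$. A surface of size $n$ has $4n$ edges
and $8n$ corners. We let $Q_n$ and $s_n$ be the numbers of surfaces and of simple
surfaces of size $n$, and
\[
  Q(g):=\sum_{n\geq1}Q_ng^n,\qquad S(y):=\sum_{n\geq1}s_ny^n .
\]
The surfaces of size $1$ are the \emph{pillows}, made of two copies of one
plaquette glued along their contours. Hence $s_1=D$.

The \emph{two-point function} $K(x;g)$ is the generating function of surfaces
with a marked corner located at $x\in\Z^d$. The \emph{susceptibility} and the
\emph{mass} are
\[
  \chi(g):=\sum_xK(x;g),\qquad
  m(g):=\sup\Big\{\mu\geq0:\ \sum_xK(x;g)e^{\mu x_1}<\infty\Big\}.
\]
Finally, a \emph{disk} spanning the $L_1\times L_2$ rectangle is defined like a
surface, except that the root face has degree $2(L_1+L_2)$. Its contour is sent to
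that of $[0,L_1]e_2+[0,L_2]e_3$, starting from the origin in the direction $e_2$.
The \emph{Wilson loop} $W_{L_1,L_2}(g)$ is the sum of $g^{N/2}$ over these disks,
$N$ being the number of other faces.

\subsection{Outline of this paper}

Section~\ref{sec:discrete} contains the exact identities. Section~\ref{sec:enum}
is about the asymptotics of $Q_n$. The estimate on blocks,
Proposition~\ref{prop:key}, is proved in Section~\ref{ssec:key}, and the saddle
point is located in Section~\ref{ssec:saddle}. In Section~\ref{sec:asympt} we
obtain the critical exponents, the scaling limit and the area law.
Section~\ref{sec:conc} discusses what is left open.

\section{The discrete two-point function}
\label{sec:discrete}

All generating functions in this section are formal power series.

\subsection{Strands}

The dual of a quadrangulation is a connected $4$-regular planar map, which we call
a \emph{diagram}. Going straight through each vertex splits a diagram into closed
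curves, its \emph{strands}. The \emph{length} of a strand is its number of edges.

\begin{lem}\label{lem:strands}
  A rooted quadrangulation whose diagram has $c$ strands underlies at most
  $D^{c-1}$ surfaces. If it underlies at least one, then no strand crosses
  itself, any two strands cross an even number of times, and the number of faces
  is even.
\end{lem}

\begin{proof}
  Orient each strand. Opposite sides of a plaquette are translates of each other,
  so $\phi$ has the same increment, from left to right, on all the edges crossed
  by a given strand. These $c$ elements of $E$ determine $\phi$. At each vertex
  of the diagram the two increments are orthogonal, which excludes
  self-crossings. Two transverse simple closed curves on the sphere cross an even
  number of times.

  The increment of the strand crossing the root edge is prescribed. By
  connectedness, the other strands can be listed so that each one crosses an
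  earlier strand, which leaves at most $D$ choices for each.
\end{proof}

\subsection{The block decomposition of surfaces}

We orient each edge $e$ of a rooted quadrangulation from its endpoint $e^-$
nearer to the root vertex to its other endpoint $e^+$. This makes sense because
the map is bipartite. In a surface, the \emph{direction} of $e$ is
$\ve(e):=\phi(e^+)-\phi(e^-)\in E$.

We use the classical bijection \cite{Tut63} in the form given in
\cite[Proposition~2.1]{BGM26}. A rooted quadrangulation is obtained in a unique
way from a simple one, its \emph{root block}, by \emph{decorating} some edges. To
decorate $e$, one opens it into a $2$-gon and fills this with a rooted
quadrangulation slit along its root edge, the root vertex being placed at $e^-$.
Iterating inside the decorations gives a rooted tree of \emph{blocks}. Each face
belongs to exactly one block.

\begin{prop}\label{prop:subst}
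  We have $Q(g)=S(y)$, where $y=g\,(1+Q(g))^4$.
\end{prop}

\begin{proof}
  The condition on $\phi$ is a condition on each face. It thus holds for a
  quadrangulation if and only if it holds for the root block and for all the
  decorations. The root edge of the decoration of $e$ must be sent to
  $(\phi(e^-),\phi(e^+))$. By the symmetries of the lattice, such decorations are
  counted by $Q(g)$. A block of size $j$ has $4j$ edges, and so receives the
  weight $g^j(1+Q)^{4j}=y^j$.
\end{proof}

From now on $g$ and $y$ are related in this way. Explicitly,
\begin{equation}\label{eq:gy}
  g=g(y):=\frac{y}{(1+S(y))^4},\qquad
  \frac{y\,g'(y)}{g(y)}=\frac{1-\tau(y)}{1+S(y)},\qquad
  \tau(y):=\sum_{j\geq1}(4j-1)s_jy^j .
\end{equation}

\subsection{The two-point function as a geometric series}

We give a vertex $v$ of a surface with root vertex $v_0$ the weight
$\omega(v):=t^{\dist(v_0,v)}e^{ip\cdot\phi(v)}$. Let $\hat K(t,p,g)$ be the
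generating function of surfaces with a marked corner, counted with the weight
$\omega$ of its vertex. At $t=1$ this is the Fourier transform of $K$.

For $\ve\in E$, let $\cS_\ve$ be the set of simple surfaces whose root edge is
sent to $(0,\ve)$. We define a matrix and a vector indexed by $E$:
\[
  T_{\ve\ve'}(t,p,y):=\sum_{B\in\cS_\ve}y^{|B|}
    \sum_{\substack{e\text{ not the root edge}\\ \ve(e)=\ve'}}\omega(e^-),
  \qquad
  F_\ve(t,p,y):=\sum_{B\in\cS_\ve}y^{|B|}\sum_{\text{corners}}\omega(v),
\]
where $v$ is the vertex of the corner. The following is the lattice analog of
\cite[Proposition~2.2]{BGM26}.

\begin{prop}\label{prop:twopoint}
  We have $\hat K(t,p,g)=(\cC F)_{e_1}$, where
  \begin{equation}\label{eq:chain}
    \cC(t,p,y):=(1+S(y))\,\big(I-T(t,p,y)\big)^{-1}.
  \end{equation}
\end{prop}

\begin{proof}
  A path that enters and leaves a decoration, or its complement, does so through
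  two adjacent vertices. Distances within the root block, or within a decoration,
  are therefore the same as in the whole surface. A path from $v_0$ to a vertex
  $v$ of the decoration of $e$ visits $e^-$ or $e^+$. Since
  $\dist(v_0,e^+)=\dist(v_0,e^-)+1$, some geodesic visits $e^-$, and
  \begin{equation}\label{eq:additive}
    \dist(v_0,v)=\dist(v_0,e^-)+\dist(e^-,v).
  \end{equation}
  Displacements in $\Z^d$ add up as well, so $\omega$ is multiplicative along the
  tree of blocks.

  Consider the strict ancestors of the block containing the marked corner. They
  form a \emph{chain}: a possibly empty sequence of blocks, each with a marked
  edge to which the next one is attached, and with arbitrary decorations on its
  other edges. A block of size $j$ in the chain has weight
  $g^j(1+Q)^{4j-1}=y^j/(1+S)$. If its marked edge is its root edge, then
  $\omega(e^-)=1$ and the direction is unchanged. Chains with given initial and
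  final directions are thus counted by
  \[
    \sum_{h\geq0}\Big(\frac{S\,I+T}{1+S}\Big)^h=\cC .
  \]
  The block containing the marked corner contributes $F$.
\end{proof}

\section{Asymptotic enumeration}
\label{sec:enum}

In the rest of the paper we assume $d\geq10^4$. The goal of this section is the
following result.

\begin{thm}\label{thm:enum}
  There exist $\gc>0$ and $A>0$, depending on $d$, such that
  \[
    Q_n\sim A\,\gc^{-n}\,n^{-3/2}\qquad(n\to\infty).
  \]
  Moreover $\gc^{-1}=\frac{512}{27}\,d+O(1)$ as $d\to\infty$.
\end{thm}

The pillows alone give $\tau(y)\geq3Dy$, so $\tau$ reaches $1$ no later than at
$y=1/(3D)$. We need to know that $S$ converges somewhat further. We set
\[
  \theta:=\frac7{20},\qquad y_*:=\frac\theta D>\frac1{3D}.
\]

\begin{prop}\label{prop:key}
  There is an absolute constant $C$ such that $s_j\,y_*^j\leq Cj/D$ for all
  $j\geq2$ and $d\geq10^4$. In particular, $S$ has radius of convergence at
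  least $y_*$.
\end{prop}

\subsection{Bounding the number of simple surfaces}
\label{ssec:key}

For a set $X$ of vertices of a diagram, let $\delta(X)$ be the number of edges
joining $X$ to its complement. This number is even. We call the diagram
\emph{prime} if $\delta(X)\geq4$ whenever $X$ and its complement are nonempty. By
the duality between cycles and minimal cuts, prime diagrams are the duals of
simple quadrangulations. By \cite{Tut63}, the number of rooted prime diagrams with
$V\geq1$ vertices is
\begin{equation}\label{eq:tutte}
  \frac{2\,(3V-3)!}{V!\,(2V-1)!}\leq\binom{3V}{V}\leq\Big(\frac{27}4\Big)^V .
\end{equation}

A prime diagram is \emph{admissible} if it has $N\geq4$ vertices and no strand
crosses itself. If it has $c$ strands, we give it the weight
\begin{equation}\label{eq:weight}
  w(M):=D^{c}y_*^{N/2}=\prod_{\text{strands}}\theta^{\ell/4}D^{1-\ell/4},
\end{equation}
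where $\ell$ is the length of the strand. Here we used that the lengths sum to
$2N$. A diagram with $2j$ vertices has at most $8j$ rootings. By
Lemma~\ref{lem:strands}, Proposition~\ref{prop:key} will therefore follow if we
show that
\begin{equation}\label{eq:goal}
  \sum_{M\text{ admissible, unrooted}}w(M)
  \quad\text{is bounded uniformly in }d\geq10^4 .
\end{equation}
The lengths of strands are even, and those of length at least $6$ carry a negative
power of $D$. Those of length $4$ do not, so the bound \eqref{eq:tutte} cannot be
applied directly. We first have to remove them.

\subsubsection{Short strands}

Let $M$ be admissible. A strand of length $\ell$ has two \emph{sides}, which are
open disks, and $\ell$ half-edges, called \emph{legs}, leave the strand into each
side. By primeness, if a side contains a vertex, then at least four legs lead to
vertices of that side. A strand of length $2$ would thus have no vertex on either
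side, contradicting $N\geq4$. So all the lengths are at least $4$.

We call a strand \emph{short} if it has length $4$, and \emph{long} otherwise. For
each side of a short strand there are two possibilities. Either the side contains
vertices, and all four legs lead to them. Or it is \emph{empty}: it contains no
vertex, and the legs pair up into two disjoint edges, called \emph{chords}. A short
strand is a \emph{clip} if it has an empty side, and a \emph{ring} otherwise.

\begin{lem}\label{lem:clip}
  If $N\geq8$, a short strand that crosses another short strand is a clip.
\end{lem}

\begin{proof}
  Let $\Gamma$ and $\Gamma'$ be short strands that cross. If they crossed four
  times, they would form the whole diagram and $N$ would be $4$. So they cross
  twice, and $\Gamma'$ has one arc in each side of $\Gamma$. The two remaining
  vertices of $\Gamma'$ are crossings with one third strand $\Gamma''$.

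  If these two vertices lie on the same arc, then the other arc is a chord of
  $\Gamma$, and $\Gamma$ is a clip. Otherwise $\Gamma''$ visits both sides of
  $\Gamma$, and accounts for the two remaining vertices of $\Gamma$. Each of the
  four regions cut out by $\Gamma\cup\Gamma'$ is bounded by an arc of $\Gamma'$,
  which $\Gamma''$ crosses once, and an arc of $\Gamma$, which $\Gamma''$ crosses
  at most twice. By parity, exactly two legs enter each region. By primeness no
  region contains a vertex, so that $N=6$, a contradiction.
\end{proof}

Assume now $N\geq8$. Each clip has exactly one empty side, which we call its
\emph{disk}. If two clips cross, they do so twice, and their disks meet in a lens
bounded by one chord of each. If they do not cross, their closed disks are
disjoint, since a disk contains no vertex. A clip crosses at most two other
strands, so the clips are organized in paths and cycles of consecutively crossing
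strands.

A cycle of clips crosses nothing else and is thus the whole diagram. Its disks
overlap cyclically, and the diagram is determined by its number of strands. We call
it a \emph{necklace}.

A maximal path of $k\geq1$ clips is called a \emph{ladder}. The union of its closed
disks is a closed disk, in which the picture depends only on $k$: there are $k$
circles overlapping in a row, and one additional chord at each end. By
Lemma~\ref{lem:clip}, these two chords belong to long strands. Thus a ladder has
exactly four crossings with long strands, and four half-edges leave it, in two
adjacent pairs. Lemma~\ref{lem:clip} also shows that a ring crosses only long
strands. In particular, the rings and the ladders are pairwise disjoint.

\subsubsection{The kernel}

Let $M$ be admissible, with $N\geq8$, and not a necklace. Its \emph{kernel} $M_0$
is obtained by contracting the disk of each ladder to a vertex, and then erasing
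all the rings. The vertices of $M_0$ are the ladders and the crossings of two long
strands.

\begin{lem}\label{lem:kernel}
  The kernel is a prime diagram, and each ring separates its vertices into two
  nonempty sets joined by four edges. The diagram $M$ is determined by $M_0$, the
  multiset of these cuts, and the following data: which vertices are ladders, and,
  for each ladder, its length and one of the two ways of grouping its four
  half-edges in adjacent pairs.
\end{lem}

\begin{proof}
  Contracting the ladders preserves primeness, because a cut of the contracted map
  is a cut of $M$. Each side of a ring contains a side of a ring, possibly itself,
  with no ring inside. That side contains a vertex, which lies on no ring. Hence
  each side of each ring contains a vertex of $M_0$.

  We now erase the rings one at a time. Suppose that the current diagram is prime,
  and let $Y,Y'$ be the sets of vertices on the two sides of the next ring. Both
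  are nonempty, so after the erasure they are joined by exactly four edges. For a
  nonempty set $X$ contained in $Y$ or in $Y'$, the erasure does not change
  $\delta(X)$, so $\delta(X)\geq4$. The same holds if the complement $X^c$ is
  nonempty and contained in $Y$ or in $Y'$. In the remaining case, $X\cap Y$ and
  $X^c\cap Y'$ are nonempty, and submodularity of the cut function gives
  \[
    \delta(X)+\delta(Y)\geq\delta(X\cap Y)+\delta(X^c\cap Y')\geq8 .
  \]
  As $\delta(Y)=4$, we again get $\delta(X)\geq4$. So $M_0$ is prime.

  A ring meets the edges of $M_0$ at four points and separates its vertices
  nontrivially. By primeness, these points lie on four distinct edges, which form
  a minimum cut. Such a cut is a $4$-cycle of the dual map, so it determines the
  successive edges and faces visited by the ring. The rings crossing a given edge
  are nested, which fixes the order of their crossings along that edge. Rings with
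  the same cut are interchangeable. We can therefore redraw all the rings from the
  multiset of cuts, and then expand the ladders.
\end{proof}

To count the multisets of cuts, we use the cactus theorem of Dinits, Karzanov and
Lomonosov \cite{DKL76}; see \cite{FF09} for a short proof. A \emph{cactus} is a
connected multigraph in which each edge lies on exactly one cycle. The theorem
states that the vertices of any connected multigraph can be mapped to those of a
cactus, in such a way that its minimum cuts are exactly the preimages of the cuts
of the cactus formed by two edges of one cycle.

\begin{lem}\label{lem:rings}
  Let $M_0$ be a prime diagram with $V$ vertices and let $0<z<1$. The sum of $z^k$
  over the multisets of $k\geq0$ cuts of size four that can be drawn as disjoint
  simple closed curves is at most $(1-\sqrt z)^{-2V}$.
\end{lem}

\begin{proof}
  Follow an Eulerian tour of the cactus, starting at the image of a vertex $v_1$
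  of $M_0$. List the vertices of $M_0$, beginning with $v_1$, in the order in which
  their images are first visited. The tour crosses each two-edge cut exactly
  twice. So, for each minimum cut of $M_0$, the side not containing $v_1$ is an
  interval of the list.

  Disjoint curves give intervals that are pairwise nested or disjoint. By matching
  parentheses, such a multiset is determined by the numbers of intervals that start
  and that end at each vertex. These are $2V$ nonnegative integers with sum $2k$.
\end{proof}

\subsubsection{Summation}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
  Let $a:=\theta^{1/2}D^{-1/6}$. In \eqref{eq:weight}, a short strand contributes
  $\theta$. A long strand of length $\ell$ contributes at most $a^{\ell/2}$,
  because $1-\ell/4\leq-\ell/12$ for $\ell\geq6$. In particular $w(M)\leq1$, so
  the finitely many diagrams with $N<8$ have a bounded total weight. The necklaces
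  have total weight at most $\sum_c\theta^c$.

  For the other diagrams, we distribute the bound $a^{\ell/2}$ as a factor
  $a^{1/2}$ for each passage of a long strand through a vertex. Then $w(M)$ is at
  most the product of
  \begin{itemize}
    \item a factor $a$ for each crossing of two long strands,
    \item a factor $\theta^ka^2$ for each ladder of $k$ clips,
    \item a factor $\theta a^2$ for each ring.
  \end{itemize}
  Root the kernel arbitrarily. By \eqref{eq:tutte} and Lemmas~\ref{lem:kernel}
  and~\ref{lem:rings}, the total weight of these diagrams is at most
  $\sum_{V\geq1}\varrho^V$, where
  \[
    \varrho:=\frac{27}4\Big(a+\frac{2\theta a^2}{1-\theta}\Big)
             \big(1-a\sqrt\theta\big)^{-2}.
  \]
  For $d\geq10^4$ we have $D>5.2^6$, and hence $a<0.114$. This gives
  $a+\frac{14}{13}a^2<0.128$ and $a\sqrt\theta<0.0675$, so that
  \[
    \varrho<\frac{0.864}{0.9325^2}<0.995 .
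  \]
  This proves \eqref{eq:goal}.
\end{proof}

\subsection{Saddle-point approximation}
\label{ssec:saddle}

By Proposition~\ref{prop:key}, $\tau$ is analytic for $|y|<y_*$. It increases on
$[0,y_*)$ and satisfies $\tau(y)\geq3Dy$. There is thus a unique $\ys$ with
\begin{equation}\label{eq:ys}
  \tau(\ys)=1,\qquad 0<\ys\leq\frac1{3D}<y_* .
\end{equation}
By \eqref{eq:gy}, $g(y)$ increases on $[0,\ys]$ and has a saddle point at $\ys$. We
set
\[
  \gc:=g(\ys),\qquad q:=1+S(\ys)=4\ys S'(\ys),\qquad
  v:=\frac{\ys\tau'(\ys)}q,\qquad \alpha:=q\sqrt v .
\]
On the circle $y=\ys e^{i\vartheta}$, equation \eqref{eq:gy} gives, as
$\vartheta\to0$,
\begin{equation}\label{eq:central}
  1-\tau(y)=-iqv\vartheta+O(\vartheta^2),\qquad
  \log\frac{g(y)}{\gc}=\frac{v\vartheta^2}2+O(\vartheta^3).
\end{equation}
The series $1+S$ has nonnegative coefficients, the first two being positive. Hence
there are $c',C'>0$ such that, for all $|\vartheta|\leq\pi$,
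\begin{equation}\label{eq:tail}
  \Big|\frac{\gc}{g(y)}\Big|=\Big|\frac{1+S(y)}{q}\Big|^4\leq e^{-c'\vartheta^2},
  \qquad |1-\tau(y)|\leq C'|\vartheta| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:enum}]
  By Proposition~\ref{prop:subst} and Lagrange inversion,
  \[
    Q_n=\frac1{2\pi n}\int_{-\pi}^{\pi}yS'(y)\,g(y)^{-n}\,d\vartheta .
  \]
  We substitute $\vartheta=s/\sqrt{vn}$. By \eqref{eq:central}, \eqref{eq:tail} and
  dominated convergence,
  \begin{equation}\label{eq:Qn}
    Q_n\sim\frac{q}{4\sqrt{2\pi v}}\,\gc^{-n}n^{-3/2}.
  \end{equation}
  Proposition~\ref{prop:key} also gives $S(y)=Dy+O(1/D)$ and $\tau(y)=3Dy+O(1/D)$,
  uniformly for $0\leq y\leq1/(3D)$. Therefore $D\ys=\frac13+O(1/D)$,
  $q=\frac43+O(1/D)$, and $\gc^{-1}=q^4/\ys=\frac{256}{27}D+O(1)$.
\end{proof}

In particular $Q$ has radius of convergence $\gc$. For $0\leq g\leq\gc$, the series
$y=g(1+Q(g))^4$ sums to the preimage of $g$ in $[0,\ys]$.

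\section{Asymptotic analysis of the two-point function}
\label{sec:asympt}

We first state the conclusions of \cite{DFJ84}, now free of hypotheses.

\begin{thm}\label{thm:exponents}
  Let $d\geq10^4$. There exist $A_1,A_2>0$ such that, as $g\uparrow\gc$,
  \[
    \chi(g)\sim A_1\Big(1-\frac g{\gc}\Big)^{-1/2},\qquad
    m(g)\sim A_2\Big(1-\frac g{\gc}\Big)^{1/4},
  \]
  and, for every $p\in\R^d$,
  \begin{equation}\label{eq:free}
    \frac1{\chi(g)}\sum_xK(x;g)\,e^{i\,m(g)\,p\cdot x}\longrightarrow\frac1{1+|p|^2}.
  \end{equation}
  Moreover, there exists $A_3$ such that, for all $0<g\leq\gc$ and $L_1,L_2\geq1$,
  \begin{equation}\label{eq:area}
    W_{L_1,L_2}(g)\leq A_3^{L_1+L_2}\,e^{-L_1L_2/50}.
  \end{equation}
\end{thm}

To state the scaling limit, fix $r\geq1$. A \emph{shape} is a non-plane tree with
leaves labeled $0,1,\ldots,r$ and inner vertices of degree three. There are
$(2r-3)!!$ shapes, with the convention $(-1)!!=1$, and each has $2r-1$ edges, which
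we call \emph{branches}. Choose a shape and branch lengths $h_b>0$ with the joint
density
\begin{equation}\label{eq:aldous}
  He^{-H^2/2},\qquad H:=\sum_bh_b .
\end{equation}
This is a probability density, since
$\int_0^\infty\frac{H^{2r-1}}{(2r-2)!}e^{-H^2/2}dH=1/(2r-3)!!$. Given the lengths,
attach to the branches independent centered Gaussian vectors $\xi_b\in\R^d$ with
covariance $h_bI$. Let $\mathsf d_{ij}$ be the sum of the $h_b$ between the leaves
$i$ and $j$, and $\mathsf X_i$ the sum of the $\xi_b$ between $0$ and $i$. These are
the finite-dimensional marginals of the Brownian tree, and of the Brownian motion
indexed by it \cite{Ald93a,Ald93b}.

\begin{thm}\label{thm:limit}
  Let $d\geq10^4$. There exist $c_1,c_2>0$ with the following property. Consider a
  uniform surface of size $n$, with root vertex $v_0$, and let $v_1,\ldots,v_r$ be
  the vertices of $r$ independent uniform corners. Then, as $n\to\infty$,
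  \[
    \Big(\frac{\dist(v_i,v_j)}{c_1n^{1/2}},\ \frac{\phi(v_i)}{c_2n^{1/4}}\Big)_{0\leq i,j\leq r}
    \longrightarrow\big(\mathsf d_{ij},\mathsf X_i\big)_{0\leq i,j\leq r}
  \]
  in distribution.
\end{thm}

As $r$ is arbitrary, this says that the surface converges to the Brownian tree in
the Gromov--Prokhorov sense, and that its rescaled mass distribution in $\R^d$
converges to the integrated super-Brownian excursion.

\subsection{Analytic preliminaries}

In a block of size $j$, distances and displacements are at most $4j$. Since
$\ys<y_*$, the entries of $T$ and $F$ are therefore analytic in a complex
neighborhood of $(t,p,y)=(1,0,\ys)$. Any signed permutation $\pi$ of the coordinates
satisfies
\begin{equation}\label{eq:sym}
  T_{\pi\ve,\pi\ve'}(t,\pi p,y)=T_{\ve\ve'}(t,p,y).
\end{equation}
Hence all the rows and columns of $T(t,0,y)$ have the same sum $\tau(t,y)$, and
$\tau(1,y)=\tau(y)$.

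We will need the terms of $T$ that come from pillows. The pillow spanned by the root
direction $\ve$ and by an orthogonal direction $\ve'$ has three non-root edges. For
them, the triple $(\dist(v_0,e^-),\phi(e^-),\ve(e))$ equals
\begin{equation}\label{eq:pillow}
  (0,0,\ve'),\qquad(1,\ve,\ve'),\qquad(1,\ve',\ve).
\end{equation}
It follows that $\kappa:=\partial_t\tau(1,\ys)$ is positive, and that $T(1,0,\ys)$
is an irreducible doubly stochastic matrix.

\begin{lem}\label{lem:eigen}
  Near $(1,0,\ys)$, the matrix $T$ has a simple eigenvalue $\lambda(t,p,y)$, with
  spectral projector $\Pi(t,p,y)$, both analytic, such that
  \[
    (I-T)^{-1}=\frac{\Pi}{1-\lambda}+O(1)\qquad\text{whenever }\lambda\neq1 .
  \]
  We have $\Pi(1,0,\ys)\one=\one$, where $\one$ is the all-ones vector. Furthermore,
  there exists $\sigma>0$ such that, as $(t,p,y)\to(1,0,\ys)$,
  \begin{equation}\label{eq:lambda}
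    \lambda(t,p,y)=\tau(t,y)-\frac{\sigma^2}2\,p\cdot p+o(|p|^2).
  \end{equation}
\end{lem}

\begin{proof}
  By the Perron--Frobenius theorem, $1$ is a simple eigenvalue of $T(1,0,\ys)$, with
  eigenvector $\one$. The first statements follow by analytic perturbation. We have
  $\lambda(t,0,y)=\tau(t,y)$, and by \eqref{eq:sym} $\lambda$ is invariant under
  signed permutations of $p$. Its expansion in $p$ thus has no linear term, and its
  quadratic term is a multiple of $p\cdot p$. It remains to show that $\sigma^2>0$.

  View the terms of $T(1,0,\ys)$ as the law of a step
  $(\ve',x)=(\ve(e),\phi(e^-))$ given $\ve$, and take $\ve$ uniform in $E$. By
  symmetry $x_1$ is centered. By irreducibility, there is then a function
  $\psi:E\to\R$ such that $Z:=x_1+\psi(\ve')-\psi(\ve)$ is centered given $\ve$.
  For small real $\mu$, conjugate $T(1,-i\mu e_1,\ys)$ by the diagonal matrix
  $e^{\mu\psi}$. The result is a nonnegative matrix with row sums
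  \[
    \mathbb E[e^{\mu Z}\mid\ve]=1+\frac{\mu^2}2\,\mathbb E[Z^2\mid\ve]+O(\mu^3).
  \]
  Its Perron eigenvalue is the average of these sums against the normalized left
  Perron vector, which tends to the uniform one as $\mu\to0$. Hence
  $\sigma^2=\mathbb E[Z^2]$. By \eqref{eq:pillow}, the step with $\ve=\ve'=e_2$ and
  $x=e_1$ has positive probability, and for it $Z=1$.
\end{proof}

\subsection{The susceptibility and the mass}

Let $g\uparrow\gc$, so that $y\uparrow\ys$. By \eqref{eq:gy} we have
$1-\tau(y)\sim qv\log(\ys/y)$ and $\log(\gc/g)\sim\frac v2\log^2(\ys/y)$. Therefore
\begin{equation}\label{eq:gap}
  1-\tau(y)\sim\alpha\sqrt{2(1-g/\gc)} .
\end{equation}
Since $F(1,0,y)=8yS'(y)\one$, Proposition~\ref{prop:twopoint} gives
\[
  \chi(g)=\frac{8yS'(y)(1+S(y))}{1-\tau(y)}\sim\frac{2q^2}{1-\tau(y)} ,
\]
which is the first claim of Theorem~\ref{thm:exponents}.

For small $\mu\geq0$, the matrix $T(1,-i\mu e_1,y)$ is nonnegative and irreducible,
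and the vector $F(1,-i\mu e_1,y)$ is positive and finite. So
$\sum_xK(x;g)e^{\mu x_1}$ is finite if and only if $\lambda(1,-i\mu e_1,y)<1$. By
convexity, the values of $\mu\geq0$ for which this sum is finite form an interval.
Hence \eqref{eq:lambda} yields
\[
  m(g)^2\sim\frac{2(1-\tau(y))}{\sigma^2},
\]
and the second claim follows from \eqref{eq:gap}. Finally, for real $p$ we get
$1-\lambda(1,m(g)p,y)\sim(1-\tau(y))(1+|p|^2)$. Together with
Proposition~\ref{prop:twopoint} and Lemma~\ref{lem:eigen}, this proves
\eqref{eq:free}.

\subsection{The scaling limit}

We now prove Theorem~\ref{thm:limit}. There are $(8n)^rQ_n$ surfaces of size $n$
with $r$ marked corners. In the tree of blocks, consider the subtree formed by the
paths from the root block to the marked blocks. We call the configuration
\emph{regular} if
\begin{itemize}
  \item the marked blocks are $r$ distinct leaves of this subtree,
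  \item every block has at most two children in this subtree,
  \item the $2r-1$ \emph{special} blocks, namely those that are marked or have two
    children in the subtree, have size at most $\log n$.
\end{itemize}
A regular configuration has a shape $\mathsf t$. Each branch $b$ corresponds to a
chain, as in Proposition~\ref{prop:twopoint}, followed by a special block. Let
$\ell_b$ and $x_b$ be the total distance and displacement along this chain.

By \eqref{eq:additive}, $\phi(v_i)$ and $\dist(v_0,v_i)$ are, up to $O(\log n)$, the
sums of the $x_b$ and of the $\ell_b$ between the leaves $0$ and $i$. For distinct
$i,j\geq1$, the points $v_i$ and $v_j$ lie in the decorations of two distinct edges
of a special block, and a path between them visits an endpoint of each of these
edges. So $\dist(v_i,v_j)$ is also the sum of the $\ell_b$ between $i$ and $j$, up to
$O(\log n)$. It thus suffices to find the limit law of the shape and of the pairs
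$(\ell_b,x_b)$, and to show that regular configurations are typical.

Fix a shape $\mathsf t$, numbers $a_b>0$ and vectors $p_b\in\R^d$, and set
\[
  T_b:=T\big(e^{-a_b/\sqrt n},\,n^{-1/4}p_b,\,y\big).
\]
A marked block contributes $f:=\sum_{j\leq\log n}8js_jy^j$. A block with two children
contributes $(1+S)^{-2}$ times the bilinear map
\[
  \cV(\mathbf u,\mathbf u')_\ve:=\sum_{\substack{B\in\cS_\ve\\|B|\leq\log n}}y^{|B|}
  \sum_{e\neq e'}u_{\ve(e)}\,u'_{\ve(e')} ,
\]
where the inner sum is over ordered pairs of edges of $B$. Define vectors
$\mathbf u_b$ recursively by
\[
  \mathbf u_b:=(I-T_b)^{-1}f\one\qquad\text{or}\qquad
  \mathbf u_b:=(I-T_b)^{-1}\cV(\mathbf u_{b'},\mathbf u_{b''}),
\]
according to whether $b$ ends at a leaf or splits into $b'$ and $b''$. Let $\Psi(y)$
be the $e_1$ coordinate of $\mathbf u_b$ for the branch incident to the leaf $0$.

By \eqref{eq:chain}, the $2r-1$ chains bring $2r-1$ factors $1+S$, and the $r-1$
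branchings remove $2r-2$ of them. Hence $[g^n](1+S)\Psi$ is the sum of
\[
  \prod_b\exp\big(-a_b\ell_b\,n^{-1/2}+i\,p_b\cdot x_b\,n^{-1/4}\big)
\]
over the regular configurations of size $n$ and shape $\mathsf t$. We extract this
coefficient by a contour integral in the variable $y$, as in \cite{BGM26}. By
\eqref{eq:gy},
\begin{equation}\label{eq:contour}
  [g^n](1+S)\Psi=\frac1{2\pi}\int_{-\pi}^\pi\Psi(y)\,(1-\tau(y))\,g(y)^{-n}\,d\vartheta,
  \qquad y=\ys e^{i\vartheta}.
\end{equation}
The choice of contour is justified in the next paragraph. We substitute
$\vartheta=s/\sqrt{vn}$.

\paragraph{Tail bound.}
For $|y|\leq\ys$, the moduli of the entries in any row of $T_b$ sum to at most
$\tau(e^{-a_b/\sqrt n},\ys)=1-\kappa a_b n^{-1/2}+O(1/n)$, which is less than $1$. So
$(I-T_b)^{-1}$ is analytic on this closed disk, and the contour can indeed be moved
from a small circle to $|y|=\ys$. Moreover $(I-T_b)^{-1}=O(\sqrt n)$ there, while $f$
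and $\cV$ are bounded. By \eqref{eq:tail}, the integrand of \eqref{eq:contour} is at
most a constant times $\gc^{-n}n^{r-1}|s|e^{-c's^2/v}$. This allows the use of
dominated convergence.

\paragraph{Central approximation.}
For fixed $s$, equations \eqref{eq:central} and \eqref{eq:lambda} show that the
eigenvalue $\lambda_b$ of $T_b$ satisfies
\[
  \sqrt n\,(1-\lambda_b)\to\alpha\,(w_b-is),\qquad
  w_b:=\frac{\kappa a_b+\sigma^2|p_b|^2/2}{\alpha}>0 .
\]
We also have
\[
  f\to2q,\qquad
  \cV(\one,\one)\to4\ys\tau'(\ys)\one=\frac{4\alpha^2}q\one,\qquad
  \sqrt n\,(1-\tau(y))\to-i\alpha s .
\]
By Lemma~\ref{lem:eigen} and induction on the shape,
\[
  n^{-(r-1/2)}\,\Psi(y)\to(2q)^r\Big(\frac{4\alpha^2}q\Big)^{r-1}\prod_b\frac1{\alpha(w_b-is)} .
\]
Inserting this in \eqref{eq:contour} and dividing by $(8n)^rQ_n$, with $Q_n$ given by
\eqref{eq:Qn}, all the constants cancel:
\[
  \frac{[g^n](1+S)\Psi}{(8n)^rQ_n}\to
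  \frac1{\sqrt{2\pi}}\int_\R\frac{-is\,e^{-s^2/2}}{\prod_b(w_b-is)}\,ds
  =\int_{\R_+^{2r-1}}He^{-H^2/2}\prod_be^{-w_bh_b}\,dh_b .
\]
For the last equality, write $(w_b-is)^{-1}=\int_0^\infty e^{-(w_b-is)h_b}dh_b$ and
integrate over $s$ first.

The right-hand side is the Laplace--Fourier transform of $(c_1h_b,c_2\xi_b)_b$ under
the law \eqref{eq:aldous}, restricted to the shape $\mathsf t$, with
\[
  c_1=\kappa/\alpha,\qquad c_2=\sigma/\sqrt\alpha .
\]
Take $p_b=0$, sum over the shapes, and let $a_b\downarrow0$. Since \eqref{eq:aldous}
has total mass $1$, the probability that the configuration is regular tends to $1$,
and the probability of each shape converges. The continuity theorem then gives the
joint convergence of the shape and of $(\ell_b/n^{1/2},x_b/n^{1/4})_b$. This proves
Theorem~\ref{thm:limit}.

\subsection{The area law}

It remains to prove \eqref{eq:area}. Write $L:=L_1+L_2$, and let $\bar W(y)$ be the sum
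of $y^{N/2}$ over the simple disks spanning the rectangle. The block decomposition
applies to disks as well, the decorations being the interiors of the maximal
$2$-cycles. A simple disk with $N$ inner faces has $2N+L$ edges, so
\begin{equation}\label{eq:Wsubst}
  W_{L_1,L_2}(g)=(1+Q(g))^{L}\,\bar W(y).
\end{equation}

Take two simple disks spanning the rectangle. Their boundaries are simple cycles,
because the contour of the rectangle is. Reverse the orientation of the second map and
translate its image by $e_1$. Then join the two boundaries by a collar of $2L$
plaquettes, and root the result at the collar edge sent to $(0,e_1)$. This is a simple
surface. The two disks can be recovered from it, since the collar consists of the faces
along the strand crossing the root edge. Hence
\begin{equation}\label{eq:double}
  y^{L}\,\bar W(y)^2\leq S(y)\qquad(0<y<y_*).
\end{equation}

In projection on the plane of the rectangle, a disk covers each of the $L_1L_2$ unit
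squares with algebraic multiplicity one. So $N\geq L_1L_2$ for every disk. Let
$y_1:=e^{1/25}/(3D)$, which is smaller than $y_*$. For $g\leq\gc$ we have
$y\leq1/(3D)$ by \eqref{eq:ys}. Equations \eqref{eq:Wsubst} and \eqref{eq:double} then
give
\[
  W_{L_1,L_2}(g)\leq q^{L}\Big(\frac y{y_1}\Big)^{L_1L_2/2}\bar W(y_1)
  \leq S(y_1)^{1/2}\big(q\,y_1^{-1/2}\big)^{L}e^{-L_1L_2/50}.
\]
This completes the proof of Theorem~\ref{thm:exponents}.

\section{Conclusion, discussion}
\label{sec:conc}

\paragraph{Comparison with block-weighted quadrangulations.}
For $r=1$, Theorem~\ref{thm:limit} gives the Rayleigh distance profile found in
\cite{BGM26} for $u>9/5$. In the present model there is no block weight to tune. Its
role is played by the $2(d-1)$ directions in which a pillow can be attached to an edge.

\paragraph{The hypotheses of Durhuus, Fr\"ohlich and J\'onsson.}
We have proved that the susceptibility diverges. We make no claim about their other
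hypothesis, which concerns the coarse-grained model and amounts here to the divergence
of $\tau$ at its radius of convergence. It is enough that $\tau$ exceed $1$ before that
radius, and this is what Proposition~\ref{prop:key} provides.

\paragraph{Lower dimensions.}
Branched polymer behavior is expected for all $d\geq2$, and our proof does not reach
small dimensions. The assumption $d\geq10^4$ enters only through
Proposition~\ref{prop:key}. In any dimension $d\geq3$ where $\tau$ exceeds $1$ inside
its disk of convergence, the same arguments give the asymptotics of $Q_n$ and
Theorems~\ref{thm:exponents} and~\ref{thm:limit}, with $1/50$ replaced by some positive
constant. The main loss in our estimate is the use of \eqref{eq:tutte}, which counts all
prime diagrams as possible kernels, although those with many strands of length $6$ should
be far fewer.

\end{document}
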